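\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nm}{Nm}

\title[Global Torelli theorem for Prym varieties]{Global Torelli theorem for Prym varieties of coverings with two branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the fibres of the Prym map $\cR_{g,2}\to\mathcal A_g$ for $g\ge10$, with no assumption on the coverings. Two coverings have the same Prym variety exactly when they are linked by one tetragonal construction, by a shift over an elliptic curve or, for hyperelliptic bases, by the bigonal construction. The bound on $g$ is optimal. Outside the hyperelliptic locus the largest fibre has $8\lfloor g^2/4\rfloor$ points. We also show that, for $g\ge8$, a covering of a curve with no $g^1_4$ is determined by its Prym variety.
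\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon D\to C$ be a double covering of a smooth complex projective curve of genus $g$, with $r>0$ branch points and involution $\sigma$. Its \emph{Prym variety} $P$ is the kernel of the norm $JD\to JC$, with the polarization inherited from $JD$. This defines the \emph{Prym map} on the moduli space $\cR_{g,r}$ of such coverings. For $r=2$ the polarization is twice a principal one $\Theta$, and the Prym map is a morphism
\[
\cR_{g,2}\longrightarrow\mathcal A_g .
\]

Marcucci and Pirola \cite{MP} proved that the Prym map is generically injective for most pairs $(g,r)$, in particular for $r=2$ and $g\ge6$. The pairs they left open were treated in \cite{MN,NO1}. For $r\ge6$ the map is in fact injective, by work of Ikeda \cite{Ik} and of Naranjo and Ortega \cite{NO2}. For $r=4$ and $g\ge4$, Nagaraj and Ramanan \cite{NR} recover the covering whenever its branch divisor does not move. The method of \cite{NO2} rests on the base locus of the polarization, which is empty for $r=2$. In that case the published Torelli theorems known to us concern a general covering, or a general member of a special family \cite{NS}.

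Here we treat arbitrary coverings with two branch points $b_1,b_2$. To a finite morphism $f\colon C\to Y$ of degree $d$ we attach the curve
\[
S(f):=\{Z\in D^{(d)}:\pi_*Z\text{ is a fibre of }f\},
\]
on which $\sigma$ acts. We need three constructions.
\begin{itemize}
\item A covering $\pi'\colon D'\to C'$ is a \emph{tetragonal transform} of $\pi$ if there is $f\colon C\to\PP^1$ of degree $4$, with $f(b_1)=f(b_2)$, such that $(D',\sigma')$ is the normalization of a $\sigma$-stable component of $S(f)$. This is Donagi's construction \cite{Do}.
\item The covering $\pi$ is \emph{split over $Y$} if $D$ is the normalization of $C_1\times_YC_2$ and $\sigma=(\sigma_1,\sigma_2)$, where the $C_i\to Y$ are double coverings with involutions $\sigma_i$ and exactly one common branch point. Suppose $Y$ is elliptic, and compose $C_2\to Y$ with an automorphism $y\mapsto\pm y+t$. If there is again exactly one common branch point, the new covering is a \emph{shift} of $\pi$.
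\item If $f\colon C\to\PP^1$ has degree $2$, the \emph{bigonal curve} $\Delta(\pi)$ is the disjoint union of the normalizations of the irrational components of $S(f)$.
\end{itemize}

\begin{theorem}[Global Torelli]\label{thm:main}
Let $g\ge10$. Two distinct points $\pi,\pi'$ of $\cR_{g,2}$ have isomorphic polarized Prym varieties if and only if one of the following holds:
\begin{enumerate}
\item one of them is a tetragonal transform of the other;
\item $\pi$ is split over an elliptic curve and $\pi'$ is a shift of $\pi$;
\item $C$ and $C'$ are hyperelliptic and $\Delta(\pi)\simeq\Delta(\pi')$.
\end{enumerate}
\end{theorem}

Away from tetragonal curves we can lower the genus.

\begin{theorem}\label{thm:first}
If $g\ge8$ and $C$ has no $g^1_4$, then every $\pi\in\cR_{g,2}$ with base $C$ is the only point in its fibre of the Prym map.
\end{theorem}

The closest earlier results concern \'etale coverings. Donagi \cite{Do} conjectured that chains of tetragonal constructions account for the fibres. Debarre \cite{De1} studied tetragonal curves of genus at least $13$ which are not hyperelliptic, trigonal or bielliptic. Bielliptic curves were studied by Debarre \cite{De2} and Naranjo \cite{Na1,Na2}; there the analogue of a shift moves in a continuous family. For $r=2$, the general fibre on the hyperelliptic locus is described in \cite{NO2}, and coverings of trigonal curves are considered in \cite{LO}.

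The proof has two parts. Following Mumford \cite{Mu2}, we divide the singular points of $\Theta$ into stable and exceptional ones. Welters \cite{We} had the idea of recovering the Abel--Prym curve from the translates of $\Theta$ containing the stable singularities (see also \cite{LN}). We carry this out cohomologically and show that, for two distinct coverings with the same Prym variety, the stable singularities of each meet the exceptional singularities of the other in dimension at least $g-6$. In the second part we examine the large exceptional loci. Most of the work goes into trigonal curves and double coverings of curves of genus $1$ or $2$, where $\Sing\Theta$ can have excess dimension.

We give two applications.

\begin{cor}\label{cor:size}
Let $g\ge10$ and let $C$ be non-hyperelliptic. The fibre through $\pi$ has at most three points, unless $\pi$ is split over an elliptic curve. In that case it has at most $8\lfloor g^2/4\rfloor$ points, and this value is attained for every $g$.
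\end{cor}

The second is a nodal variant of Verra's example \cite{Ve}.

\begin{theorem}\label{thm:nine}
Theorem \ref{thm:main} is false for $g=9$.
\end{theorem}

We do not obtain a complete list of the fibres for $g\le9$. Curves without a $g^1_4$ exist only for $g\ge7$, and we do not know whether Theorem \ref{thm:first} holds for $g=7$.

\subsection{Plan of the paper}
Section \ref{sec:first} studies $\Sing\Theta$ and ends with the proof of Theorem \ref{thm:first}. Section \ref{sec:global} proves Theorem \ref{thm:main}. The applications are in Section \ref{sec:appl}.

\subsection{Notation and preliminaries}\label{sec:prelim}

\begin{enumerate}
\item We often write line bundles additively. We put $\bar Z:=\pi_*Z$ and $\pi_*\cO_D=\cO_C\oplus\eta^{-1}$, and $R$ is the ramification divisor. Objects attached to $\pi'$ carry a prime. In an abelian variety, $nA$ is the sum of $n$ copies of a subvariety $A$, $[2]A$ is its image under multiplication by $2$, and $A\approx A'$ means equality up to translation. Stabilizers are groups of translations. Degrees of curves in $P$ refer to $\Theta$.

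\item The \emph{Abel--Prym curve} $\Gamma\subset P$ is the image of $a(x):=x-\sigma x$. Take any ramified double covering with $D$ non-hyperelliptic. Then $a$ sends $R$ to $0$ and identifies no other points. So $D$ is the normalization of $\Gamma$, and $0$ is the only point with several branches. Hence $\Gamma$ has trivial stabilizer, and $\Gamma$, known up to translation, determines $\pi$. For $r=2$ it has class $2\Theta^{g-1}/(g-1)!$ and degree $2g$.

\item\label{it:corr} To \emph{flip} a point $x$ of a divisor on $D$ is to replace it by $\sigma x$. For $f\colon C\to Y$, the monodromy of $D\to Y$ consists of signed permutations. A small loop around $y$ changes an odd number of signs exactly when $y$ lies under just one of $b_1,b_2$. So if $Y=\PP^1$ and $f(b_1)=f(b_2)$, then $S(f)$ has two \emph{halves}; two lifts of a general fibre lie in the same half when they differ by an even number of flips.

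Let $S$ be the normalization of a union of components of $S(f)$. The map $Z\mapsto\cO_D(Z)$ induces $T\colon JS\to JD$, with transpose $T^t$ induced by $x\mapsto\sum_{Z\ni x}Z$. Counting incidences in a general fibre gives the following.
\begin{itemize}
\item For $d=2$ and the whole of $S(f)$, both $TT^t$ and $T^tT$ equal $1-\sigma$, up to a term factoring through the norm to $JY$.
\item Let $Y=\PP^1$. For $d=3$ and the whole of $S(f)$, or $d=4$ and a half, $TT^t=2(1-\sigma)$.
\end{itemize}
The degree of $\Theta_{JD}$ on $S$ is the trace of $TT^t$ on $T_0JD$. So in the second case the image of $S$ lies in a translate of $P$, generates $P$, and has degree $2g$ as a cycle.

\item We use Castelnuovo's bound \cite{ACGH}. Non-degenerate integral curves of degree $8$ in $\PP^3$, $10$ in $\PP^4$, $12$ in $\PP^5$ and $n+2$ in $\PP^n$ ($n\ge4$) have arithmetic genus at most $9$, $9$, $10$ and $2$ respectively. Thus a curve of genus $\ge10$ with a $g^3_8$ or a $g^4_{10}$ is hyperelliptic or bielliptic. We also use the Castelnuovo--Severi inequality. In genus $\ge10$ it shows that two pencils of degree $\le4$ never generate the function field. It also shows that there is at most one map among the following: a trigonal pencil, or a double covering of a curve of genus $\le2$.
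\end{enumerate}

The next lemma is in the spirit of the classical theory of translation manifolds.

\begin{lemma}\label{lem:sums}
Let $A$ be an irreducible curve generating an abelian variety of dimension $p$. For $n<p$, the sum $nA$ has dimension $n$ and finite stabilizer. Suppose $1\le n\le p-2$ and $nA=A'+X$, with $A'$ and $X$ irreducible of dimensions $1$ and $n-1$. Then $A'\approx A$.
\end{lemma}
\begin{proof}
A general tangent space of $nA$ is spanned by $n$ general points of the Gauss image of $A$, which spans $\PP^{p-1}$. This gives the first assertion.

In the local parameters $t_1,\dots,t_n$ of the summands, the second fundamental form of $nA$ is $\mathrm{II}=\sum\nu_i\,dt_i^2$. The normal vectors $\nu_i$ are pairwise independent, since $n\le p-2$ and two general tangent lines of the Gauss image are skew. If $u$ is tangent to $A'$, then $\mathrm{II}(u,\cdot)$ vanishes on the tangent space of $X$, so it has rank at most $1$. Hence $u$ is a coordinate direction, and for general $z\in X$ only one $t_i$ varies along $A'+z$.
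\end{proof}

\section{A Torelli theorem for non-tetragonal curves}\label{sec:first}

\subsection{The theta divisor}\label{sec:theta}

Glue $b_1$ to $b_2$, and glue the two points of $R$. We get an admissible covering $D_0\to C_0$, where $C_0$ has arithmetic genus $g+1$ and dualizing sheaf $\omega_0$. We recall the following from \cite{Mu1,Mu2,Be1}; for (b) see also \cite{SV}.

\begin{enumerate}
\item[(a)] Let $L$ be a line bundle on $D_0$ with $\Nm L=\omega_0$. The parity of $h^0(L)$ changes if we replace $L$ by $L(\sigma x-x)$, with $x$ a smooth point. It also changes if we change the sign of the gluing at the node. The bundles with $h^0(L)$ even form a torsor $P^+$ under $P$, and $\Theta=\{L\in P^+:h^0(L)>0\}$.

\item[(b)] Let $\cL$ be a Poincar\'e bundle on $D_0\times P^+$ whose restrictions $\cL_x$ lie in $\Pic^0(P^+)$, and let $K$ be its derived direct image on $P^+$. Near $L$, the complex $K$ is a skew-symmetric map $\varphi\colon F\to F^*$, in degrees $0$ and $1$, with $F$ free of rank $h^0(L)$. The Pfaffian of $\varphi$ is an equation $\theta$ of $\Theta$. The derivative of $\varphi$ at $L$ is dual to the \emph{Prym--Petri map} $s\wedge t\mapsto s\,\sigma t-t\,\sigma s$ on $\wedge^2H^0(L)$.
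\end{enumerate}
We also use Shokurov's theorem \cite{Sh}, which for our coverings reads as follows.
\begin{enumerate}
\item[(c)] For $g\ge6$, $(P,\Theta)$ is a Jacobian or a product of Jacobians if and only if $C$ is hyperelliptic, or has a trigonal map $f$ with $f(b_1)=f(b_2)$.
\end{enumerate}

The \emph{stable locus} $V=\{h^0\ge4\}$ is the subscheme of $P^+$ defined by the submaximal Pfaffians of $\varphi$. The \emph{exceptional locus} $\cE$ is the closure of the set of $L\in P^+$ having two independent sections with $\sigma$-invariant ratio. By (a) and (b),
\[
\Sing\Theta=V\cup\cE,\qquad V+\Gamma+\Gamma\subset\Theta .
\]
If $L\notin\cE$ and $h^0(L)=2m$, the Prym--Petri map kills no decomposable vector, so its rank is at least $4m-3$. Therefore
\begin{equation}\label{eq:codim}
\operatorname{codim}(V\setminus\cE)\ge5,\qquad\operatorname{codim}(\{h^0\ge6\}\setminus\cE)\ge9 .
\end{equation}

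\subsection{Exceptional singularities}\label{sec:exc}

The invariant ratio of two sections of $L$ is a morphism $f\colon C\to\PP^1$. Let $d$ be its degree and $M=f^*\cO(1)$. There are two cases.
\begin{itemize}
\item \emph{Type I.} The two sections do not both vanish at the node. Then $f$ and $M$ are defined on $C_*:=C_0$, and $L=\pi^*M(Z)$ with $Z$ in the smooth locus.
\item \emph{Type II.} Both vanish at the node. Put $C_*:=C$. The pull-back of $L$ to $D$ is $\pi^*M(R+Z)$.
\end{itemize}
Write $g_*$ and $\omega_*$ for the arithmetic genus and the dualizing sheaf of $C_*$. In both cases $\bar Z\in|\omega_*-2M|$.

Let $W$ be a component of $\cE$ with $\dim W\ge g-6$. Choose an irreducible family of pairs $(f,Z)$ dominating $W$, and let $w$ be the dimension of the resulting family of bundles $M$ on $C_*$. For its general member put
\[
s:=h^0(C_*,2M)-1,\qquad k:=h^0(\omega_*-2M)=g_*-2d+s .
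\]
Finally put $e:=\dim W-g_*+7$. Then $e\ge0$, and $e\ge1$ in type II. The next lemma is a variant of the tangent space argument of \cite{Mu2}.

\begin{lemma}\label{lem:num}
We have $w\le s-2$ and $2d-6+e\le w+s\le d$.
\end{lemma}
\begin{proof}
The maps $f$ move in dimension at least $w+3$, and their tangent space is $H^0(f^*T_{\PP^1})=H^0(2M)$. This is the first inequality. The second is $\dim W\le w+k-1$.

Let $\xi\in H^1(\cO_{C_*})$ be tangent to the family at a general $M$. All sections of $M$ and of $\omega_*-jM$ deform along the family, so $\xi$ kills them. In particular $\xi$ comes from $H^0(\cO_G(G))$, where $G$ is a general fibre of $f$. The preimage $\mathcal T\subset H^0(\cO_G(G))$ of the tangent space of the family has dimension $w+h^0(M)-1$, and
\begin{equation}\label{eq:orth}
\mathcal T\ \text{ is orthogonal to }\ H^0(\omega_*-jM)\cdot H^0(jM)\big|_G\qquad(j=2,3).
\end{equation}
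For $j=2$ the latter space has dimension at least $s+1-h^0(M)$. So $w+s\le d$.
\end{proof}

The following two proofs use methods from the study of excess linear series (cf.\ \cite{Ac,FHL,Ke}). As far as we recall, the obstruction argument used for $g=8$ goes back to Coppens.

\begin{lemma}\label{lem:five}
Let $g\ge8$ and let $C$ be non-hyperelliptic. If $C_0$ has infinitely many base point free pencils of degree $5$, then $g\le9$ and $C$ has a $g^1_4$.
\end{lemma}
\begin{proof}
Let $(M_i,\Pi_i)$ be general members of a one-dimensional family of such pencils, with maps $f_i$. Their classes move in $\Pic C$, since $C$ has no $g^2_5$. As $5$ is prime, $(f_i,f_j)$ is birational for $i\ne j$. So a general fibre of one pencil imposes at least $\min(n+1,5)$ conditions on a sum of $n$ others. Hence $M_1+\dots+M_4$ is non-special, and
\[
20-g=h^0(C_0,M_1+\dots+M_4)\ge h^0(C_0,M_1+M_2+M_3)+4 .
\]
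Suppose $h^0(M_1+M_2+M_3)\ge8$. Then $g=8$, and $\omega_0-M_1-M_2-M_3$ is effective of degree $1$. This puts the threefold sum of a curve inside a translate of $-C$, which is impossible.

So multiplication is not injective on $\Pi_1\otimes\Pi_2\otimes\Pi_3$. This says that $f_3$ is the projection from a line $\ell$ of the image of $(f_1,f_2)$ in the quadric $Q\subset\PP^3$. The line is not a ruling, since $f_3$ differs from $f_1$ and $f_2$. Hence $\ell\cap Q$ has length $2$ and pulls back to a divisor in $|M_1+M_2-M_3|$. This divisor has degree $5$ and moves with $M_3$, so it contains a general point $q\in C$. The contact of a line at $q$ is at most $2$, so $\ell\cap Q$ has a second point, of multiplicity $4$ on the curve. Projecting from it gives a birational plane sextic model of $C$, on which $f_3$ is the projection from $q$. The sextic is singular, because $f_3(b_1)=f_3(b_2)$ for general $q$. The lemma follows.
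\end{proof}

\begin{prop}\label{prop:exc}
If $g\ge8$ and $C$ has no $g^1_4$, then $\dim\cE\le g-7$. If $g\ge10$, $C$ is not hyperelliptic and $W$ is as above, then the following hold.
\begin{enumerate}
\item Suppose $C$ is neither trigonal nor bielliptic. Then $W$ has type I and dimension $g-6$, and $\bar Z$ is general in its linear system. Either $d=4$ and $s=2$, or $M=\varepsilon^*m$, where $\varepsilon\colon C\to Y$ is a double covering of a curve of genus $2$ with $\varepsilon(b_1)=\varepsilon(b_2)$, and $m\in\Pic^3Y$ is general.
\item Suppose $C$ has a trigonal or bielliptic map $\varepsilon\colon C\to Y$. Then $\dim W\le g-4$ if $\varepsilon(b_1)=\varepsilon(b_2)$, and $\dim W\le g-5$ otherwise. When equality holds, the type is I and II respectively, $\bar Z$ is general, and $M$ is the $g^1_3$ or the pull-back of a general $m\in\Pic^2Y$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:num}, $d\le6-e$. Note that $\bar Z$ is general whenever $\dim W=w+k-1$.

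\emph{Step I: $d\le4$.} Here we may assume $g\ge10$. If $d=3$, then $s=2$, $w=0$ and $\dim W\le g_*-5$. If $d=4$ and $s=2$, then $e=0$. If $d=4$ and $s\ge3$, then $|2M|$ maps $C_*$ with degree two onto a smooth elliptic quartic, and $f$ factors through this map. So $s=3$, $w\le1$ and $\dim W\le g_*-5$.

\emph{Step II: $d\ge5$ and $s\ge d-1$.} If $g\le9$, the system $|\bar Z|$ contains a $g^1_4$, a $g^2_6$ or a $g^3_8$, and so $C$ has a $g^1_4$. Let $g\ge10$. If $d=5$, then $|2M|$ is birational because $5$ is prime, against Castelnuovo's bound. If $d=6$, then $e=0$, $g_*\ge11$ and $|2M|$ is not birational. So $C$ is bielliptic and $\dim W=g-6$, in agreement with (2).

In the remaining cases $e=0$, the type is I, and $(d,w,s)$ is $(5,1,3)$ or $(6,2,4)$. Lemma \ref{lem:five} excludes the first. For the second we may assume that $C$ is neither trigonal nor bielliptic. Since $w=s-2$, we have $h^0(M)=2$, and all of $H^0(2M)$ is tangent to the family of maps $f$.

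\emph{Step III: $(d,w,s)=(6,2,4)$ and $g\ge9$.} Suppose the general $f$ factors through $\varepsilon\colon C\to Y$ of degree $2$ or $3$. Then $Y$ is irrational, so $\varepsilon$ is constant in the family, and $H^0(C_0,2M)$ comes from $Y$. It maps $Y$ onto a non-degenerate curve in $\PP^4$, of degree at most $12/\deg\varepsilon$. This forces $\deg\varepsilon=2$ and a smooth image of genus $2$, which is the second case of (1).

Otherwise $\CC(C)/\CC(f)$ has no intermediate field. We have $\dim\mathcal T=3$, $\dim H^0(2M)|_G=3$ and $k=g-7\ge2$. If some ratio of two sections of $\omega_0-2M$ is not in $\CC(f)$, it preserves no proper non-zero $\CC(f)$-subspace of $\CC(C)$. Then the space in \eqref{eq:orth} for $j=2$ has dimension at least $4$, which is absurd. If all such ratios are in $\CC(f)$, then $h^0(\omega_0-3M)=k-1>0$. Riemann--Roch gives $\dim H^0(3M)|_G=5$, against \eqref{eq:orth} for $j=3$.

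\emph{Step IV: $(d,w,s)=(6,2,4)$ and $g=8$.} Here $C$ has no $g^1_4$, hence no $g^2_6$. The closure of our family in $W^1_6(C)$ is a complete surface. On it, evaluation at $x\in C$ is a section of an ample bundle of rank $2$ \cite{FL,FHL}, so it vanishes at some bundle $M_0(x)$. For general $x$, the pencil $M_0$ is base point free of degree $5$ and identifies $b_1$ and $b_2$. By Lemma \ref{lem:five} we may take it independent of $x$. So $W^1_6(C_0)$ has dimension at least $2$ at $M_0(x)$.

By the pencil trick, the tangent space there has dimension $1+h^0(\omega_0-2M_0-x)$. Also $h^0(\omega_0-2M_0)\le2$, since the degree is $6$. So equality holds, and $W^1_6(C_0)$ is smooth at $M_0(x)$.

The isolated point $M_0$ of $W^1_5(C_0)$ then has a one-dimensional tangent space, so its local ring is $\CC[t]/(t^n)$. The obstruction to extending the universal pencil to $\CC[t]/(t^{n+1})$ is a non-zero linear form on the Petri kernel $H^0(\omega_0-2M_0)$. After twisting by $x$, the obstruction becomes the restriction of this form to $H^0(\omega_0-2M_0-x)$. For general $x$ the restriction is non-zero, which contradicts smoothness.

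Finally, every curve occurring in (1) or (2) has a $g^1_4$. This gives the first assertion.
\end{proof}

\subsection{Stable singularities}

When $\pi$ and $\pi'$ have the same Prym variety, we identify the two pairs $(P^+,\Theta)$. The involutions $\sigma^*$ and $\sigma'^*$ of $P^+$ then agree, because only one point reflection preserves $\Theta$.

\begin{prop}\label{prop:key}
Let $g\ge6$, and let $\pi\not\simeq\pi'$ be coverings of non-hyperelliptic curves with the same Prym variety. Assume $\dim\Sing\Theta\le g-4$. Then $V\cap\cE'$ and $V'\cap\cE$ have dimension at least $g-6$.
\end{prop}
\begin{proof}
By symmetry, assume for a contradiction that $\dim(V\cap\cE')\le g-7$. Remove from $P^+$ this intersection and the closure of the set of points outside $\cE'$ where $h^0\ge6$ for $\pi'$. By \eqref{eq:codim}, the remaining open set $U$ has complement of codimension at least $7$.

\emph{Step I: the schemes $V$ and $V'$ agree near each $L\in V\cap U$.}
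The point $L$ lies in $V'\setminus\cE'$, and $\varphi'$ has size $4$ there. The kernel of the Prym--Petri map of $\pi'$ contains no vector isotropic for the Pl\"ucker form, so it is zero or a non-isotropic line. Thus the Hessian of $\theta$ has rank at least $5$, and $\varphi$ has size $4$ too. In an orthonormal basis $e_1,\dots,e_6$ of $\wedge^2F^*$ we can write
\[
\varphi=\sum t_ie_i,\qquad\theta=\sum t_i^2,\qquad I_V=(t_1,\dots,t_6).
\]

Choose constant vector fields $\partial_1,\dots,\partial_5$ on whose span the Hessian is non-degenerate. The ideal $J=(\partial_1\theta,\dots,\partial_5\theta)$ defines a smooth germ. After an orthogonal change of basis, $(\partial_jt_i)_{i,j\le5}$ is invertible and $\partial_jt_6(L)=0$. So modulo $J$ we have $t_i=c_it_6$ for $i\le5$, with $c_i(L)=0$. Hence $I_V=J+(t_6)$, and $\theta$ is a unit times $t_6^2$ in the factorial ring $\cO/J$. This describes $I_V$ in terms of $\theta$ alone, so $I_V=I_{V'}$ near $L$.

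If $t_6\notin J$, the $t_i$ form a regular sequence. If $t_6\in J$, then $t_6=\sum_{i\le5}c_i't_i$ with $c_i'(L)=0$. In that case a further orthogonal change of basis gives $t_6=0$, and $V$ is smooth of codimension $5$ at $L$.

\emph{Step II: the sheaf $\cF:=\mathcal H^1(K)$.}
Locally $\cF=\operatorname{coker}\varphi$. It is a Cohen--Macaulay sheaf on $\Theta$, locally free of rank $2$ outside $V$. If $\varphi$ has size $2m$, the map $\psi\mapsto\psi\wedge\varphi^{m-1}$ trivializes $\wedge^2\cF$ outside $V$. So $\wedge^2\cF|_{\Theta\setminus V}$ extends to a line bundle $\cD$ on $\Theta$, and there is a surjection
\begin{equation}\label{eq:wedge}
\wedge^2\cF\longrightarrow I_V\cD .
\end{equation}
Relative duality and $\sigma^*L=\omega_{D_0}-L$ show that $\mathcal Ext^1(\cF,\cO_{P^+})$ is a twist of $\cF$ by an element of $\Pic^0$. Taking determinants outside $V$, we find that $\cD^2$ is such a twist of $\cO_\Theta(2\Theta)$. By the Grothendieck--Lefschetz theorem, $\cD$ is the restriction of a line bundle algebraically equivalent to $\Theta$. The same holds for $\cD'$.

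We claim that \eqref{eq:wedge} splits over $U$. Since $\mathfrak{gl}_4=\mathfrak{so}_6\oplus\CC$, near a point of $V\cap U$ the sheaf $\wedge^2\cF$ is generated by the $e_i$, with relations $\sum t_ie_i$ and $t_ie_j-t_je_i$. The map \eqref{eq:wedge} sends $e_i$ to $t_i$. It is an isomorphism where the $t_i$ form a regular sequence. Where $t_6=0$, its kernel is $\cO_Ve_6$, a non-isotropic line subbundle of $\wedge^2(\cF|_V)$. Restriction to $V$ followed by orthogonal projection is a canonical retraction onto this kernel. The claim follows.

\emph{Step III: the square of $K$.}
Exchanging the factors splits $K\otimes K$ as $K_+\oplus K_-$. Locally, in degrees $0,1,2$,
\[
K_+=[\Sym^2F\to F\otimes F^*\to\wedge^2F^*],\qquad K_-=[\wedge^2F\to F\otimes F^*\to\Sym^2F^*].
\]
These are the building blocks of the J\'ozefiak--Pragacz complex \cite{JP}. We have $\mathcal H^0(K_\pm)=0$, $\mathcal H^2(K_+)=\wedge^2\cF$ and $\mathcal H^2(K_-)=\Sym^2\cF$. Outside $V$, the complex $K$ is locally a sum of two copies of $\theta\colon\cO\to\cO$. There the canonical isomorphism $\mathcal Tor_1(\cF,\cF)=\cF\otimes\cF(-\Theta)$ gives
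\begin{equation}\label{eq:H1}
\mathcal H^1(K_-)=\cD(-\Theta),\qquad\mathcal H^1(K_+)=\Sym^2\cF(-\Theta).
\end{equation}

These equalities hold on all of $U$. Indeed $\mathcal Tor_1(\cF,\cF)$ is the kernel of $\cF\otimes F\to\cF\otimes F^*$, so it has depth at least $2$ along $V$. This gives the first equality. The complex $K_-$ then shows that $\Sym^2\cF$ has projective dimension at most $3$. So it too has depth at least $2$ along $V\cap U$, whose codimension is at least $5$. This gives the second.

\emph{Step IV: if $\beta\in\Pic^0(P^+)$ and $H^0(U,\wedge^2\cF\otimes\beta)\ne0$, then $\beta=-\cL_x-\cL_y$ for some $x,y\in D_0$.}
By \eqref{eq:H1} there are exact sequences
\begin{gather*}
\mathbb H^2(U,K_+\otimes\beta)\to H^0(U,\wedge^2\cF\otimes\beta)\to H^2(U,\Sym^2\cF(-\Theta)\otimes\beta),\\
\mathbb H^4(U,K_-(-\Theta)\otimes\beta)\to H^2(U,\Sym^2\cF(-\Theta)\otimes\beta)\to H^4(U,\cD(-2\Theta)\otimes\beta).
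\end{gather*}
For a complex of vector bundles in non-negative degrees, cohomology on $U$ and on $P^+$ agree in degrees $\le5$. An anti-ample line bundle on $P^+$ has cohomology only in degree $g\ge6$. The last group vanishes, because $\cD(-2\Theta)\otimes\beta$ has a two-term resolution by such bundles.

The cohomology of a twist of $K\otimes K$ is that of a line bundle on $D_0\times D_0\times P^+$, and we compute it by projecting first to $D_0\times D_0$. For the twist by $\beta(-\Theta)$ the bundle is anti-ample on the fibres, so the group $\mathbb H^4$ vanishes. Hence $\mathbb H^2(P^+,K\otimes K\otimes\beta)\neq0$. So some $\cL_x\otimes\cL_y\otimes\beta\in\Pic^0$ has non-zero cohomology, and is therefore trivial.

\emph{Step V: conclusion.}
For a smooth point $x\in D_0'$, the sequence $0\to\cL'\to\cL'(x)\to\cL'_x\to0$ gives a map $\cL'_x\to\cF'$, dual to evaluation at $x$. For general $x,y$, the wedge of two such maps gives a non-zero section of $I_{V'}\cD'\otimes(\cL_x'\otimes\cL_y')^{-1}$. By Steps I and II it lifts over $U$ to a section of $\wedge^2\cF\otimes\beta$, with $\beta=\cD'-\cD-\cL'_x-\cL'_y$.

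Under $\Pic^0(P^+)=P$, the bundles $\cL_x$ describe a translate of $\Gamma$, and the $\cL_x'$ a translate of $\Gamma'$. So Step IV gives $\Gamma'+\Gamma'\approx\Gamma+\Gamma$. By Lemma \ref{lem:sums}, $\Gamma'\approx\Gamma$, and thus $\pi'\simeq\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Let $\pi'$ have the same Prym variety as $\pi$. By (c), $C'$ is not hyperelliptic. By Proposition \ref{prop:exc} and \eqref{eq:codim}, $\dim\cE\le g-7$ and $\dim\Sing\Theta\le g-5$. Proposition \ref{prop:key} forces $\pi'\simeq\pi$.
\end{proof}

\section{The global Torelli theorem}\label{sec:global}

Throughout this section $g\ge10$.

\subsection{The polygonal constructions}

The next two lemmas adapt classical arguments \cite{Do,Pa,Re}. We include them because we make no genericity assumption.

\begin{lemma}\label{lem:if}
If $\pi'\in\cR_{g,2}$ is a tetragonal transform of $\pi$, the two Prym varieties are isomorphic.
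\end{lemma}
\begin{proof}
Two distinct, non-opposite lifts in the same half share exactly two points. So $T^tT=2(1-\sigma')$ on $JD'$. Thus $T\colon P'\to P$ is an isogeny, and $TT^t=4$ on $P$. The divisor $T^t(x+\sigma x)$ is a fibre of $D'\to\PP^1$, so $T^t$ kills $\pi^*JC[2]=P[2]$. Hence $T^t=2u$ on $P$, and $u^tu=1$.
\end{proof}

\begin{rmk}
Over a base $Y$ of positive genus (considered in the \'etale case in \cite{IL}), $T^t\pi^*$ is the norm to $JY$ followed by pull-back. In general this does not kill $JC[2]$, and the argument yields only an isogeny.
\end{rmk}

\begin{lemma}\label{lem:jac}
If $C$ is hyperelliptic, then $P=J\Delta(\pi)$. If $C$ has a trigonal map $f$ with $f(b_1)=f(b_2)$, then $\pi$ is the only point in its fibre.
\end{lemma}
\begin{proof}
In the first case $S(f)/\sigma\to\PP^1$ is a double covering with at most two branch points. So the components of $\Delta(\pi)$ are hyperelliptic or elliptic, and $\sigma=-1$ on $J\Delta(\pi)$. Then $T^tT=2$, and $TT^t=2$ on $P$. Hence $T$ is an isomorphism onto $(P,\Theta)$.

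In the second case let $X\to\PP^1$ be the normalization of a half of $S(f)$. It has degree $4$. The curve $D$ parametrizes the pairs of points in its fibres, and $\sigma$ takes complements. As $D$ is connected, the monodromy is $A_4$ or $S_4$. Counting incidences gives $T^tT=2$ and $TT^t=1-\sigma$, so $P=JX$. Since the monodromy is primitive and $g\ge10$, $X$ has no other pencil of degree $\le4$. So $X$ is not hyperelliptic, and it determines $\pi$. We conclude by (c) and Torelli's theorem.
\end{proof}

From now until Section \ref{sec:end}, $P$ is not a Jacobian or a product of Jacobians, and $\pi'$ is a covering with the same Prym variety.

\begin{lemma}\label{lem:rec}
Let $f\colon C\to\PP^1$ have degree $3$, or degree $4$ with $f(b_1)=f(b_2)$. Suppose a component $S_1$ of $S(f)$ maps onto a translate of $\Gamma'$. Then $\pi\simeq\pi'$, or one is a tetragonal transform of the other.
\end{lemma}
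\begin{proof}
Let $S$ be $S(f)$ if $d=3$, and the half containing $S_1$ if $d=4$. It is $\sigma$-stable, and its image has degree $2g$, like $\Gamma'$. So $S_1$ maps birationally, and the other components of $S$ are contracted. Hence $S_1$ is $\sigma$-stable with normalization $D'$. On the image, $\sigma$ is the point reflection $Z\mapsto\pi^*M-Z$. As $\Gamma'$ has trivial stabilizer, $\sigma$ induces $\sigma'$. This settles $d=4$.

Let $d=3$. Since $C'$ is not hyperelliptic, $S_1$ has degree $6$ or $8$ over $\PP^1$. In degree $6$, the two remaining sheets are opposite lifts. They form one component, since otherwise $S_1$ would split. This component is contracted, and each point of $S_1$ differs from one of its points by one flip. So $\Gamma'\approx\Gamma$.

In degree $8$ we get $f'\colon C'\to\PP^1$ of degree $4$. The map $x\mapsto\sum_{Z\ni x}Z$ sends $D$ birationally and equivariantly onto a component of $S(f')$. Every symmetry of a cube acts on the four oriented diagonals with an even number of sign changes. So $f'(b_1')=f'(b_2')$.
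\end{proof}

\subsection{Theta-duals of exceptional loci}

For $W\subset P^+$ put $W^\vee:=\{\alpha\in P:W+\alpha\subset\Theta\}$.

Let $\varepsilon\colon C\to Y$ be a double covering of a curve of genus $\le2$. It ramifies at some point other than $b_1,b_2$, so the monodromy of $D\to Y$ is not cyclic. Either it is $(\mathbb Z/2)^2$, and then $\pi$ is split over $Y$ and $S(\varepsilon)$ has normalization $C_1\sqcup C_2$; or it is dihedral of order $8$. In the latter case we call $\varepsilon$ \emph{dihedral}.

\begin{lemma}\label{lem:flip}
Let $W\subset\cE$ be the closure of the image of an irreducible family of pairs $(M,Z)$, with $\bar Z$ general in $|\omega_*-2M|$. Assume one of the following.
\begin{enumerate}
\item The type is I and the fixed part of the system has degree $\le1$. The moving part is birational, or the pull-back of a birational system by a dihedral $\varepsilon$.
\item The type is II. The system is very ample, or the pull-back of a very ample system by a dihedral $\varepsilon$ with $\varepsilon(b_1)\ne\varepsilon(b_2)$.
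\end{enumerate}
Then $\pi^*M+\alpha$ is effective on $D$ for every $\alpha\in(W\cup\sigma W)^\vee$. If there is no fixed part, then $W=\sigma W$.
\end{lemma}
\begin{proof}
\emph{Step I: monodromy.} Suppose the moving part is birational, and let $x_1,x_2$ be two moving points of $Z$. The triples $(x_1,x_2,\bar Z)$ form an irreducible variety. So we can move along a path until $\bar Z$ is close to a general simply tangent divisor and $(x_1,x_2)$ is close to some $(x,\sigma x)$. We turn once around the discriminant and return along the same path. This flips $x_1$ and $x_2$ and nothing else.

In the dihedral case the flags $(x\in u)$, with $u\in S(\varepsilon)$, form an irreducible curve. Take $x_1,x_2$ over different points of $Y$, and bring their flags close to $(x\in x+x')$ and $(\sigma x\in\sigma x+x')$. The same loop flips just $x_1$ and $x_2$.

So in both cases we obtain every even number of flips of the moving part. Since $\deg Z$ is even, $W\cup\sigma W$ contains the bundles given by every even number of flips of $Z$. Under (2), a loop around a general divisor through $b_1$ produces an odd number of flips, so we obtain all the lifts of $\bar Z$. The last assertion is now clear.

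\emph{Step II: parity.} Consider the bundles on $D_0$ of norm $\omega_0$ given by all lifts $Z'$ of $\bar Z$, with both gluings in type II, and twist them by $\alpha$. All have sections: those with even $h^0$ by Step I, and the others by parity. Choose one, $L$, with $h^0$ minimal.

If some $x\in Z'$ were not a base point of $L$, then $h^0(L(\sigma x-x))\le h^0(L)$. By (a) the inequality would be strict, against minimality. In type II the node is a base point for the same reason, using the other gluing. Removing these base points leaves a section of $\pi^*M+\alpha$.
\end{proof}

\begin{lemma}\label{lem:trig}
Let $f$ be a trigonal map on $C$. The image of $S(f)$ in $\Pic D$ has a single component $A$ of dimension one. It has degree $2g$, generates $P$, has trivial stabilizer, and determines $\Gamma$ up to translation. The locus $\cE$ has a single component $W$ of dimension $g-5$, and $W^\vee$ is the union of $A+A-\pi^*M$ and a set of dimension at most one.
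\end{lemma}
\begin{proof}
By (c), $f(b_1)\neq f(b_2)$. So the parity of lifts defines a double covering $\PP^1\to\PP^1$, over which $S(f)$ has degree $4$. The monodromy acts on the four pairs of opposite lifts through a group of order divisible by $3$. There are two cases.
\begin{itemize}
\item The group fixes a pair. This pair gives a rational component, which is contracted. As in Lemma \ref{lem:rec}, the other component $S_1$ has normalization $D$ and image $A\approx\Gamma$. Here $S_1$ is trigonal.
\item The group contains $A_4$. Then $S_1:=S(f)$ is irreducible, and its pencil of degree $4$ is primitive. As $S_1$ generates $P$, it has genus $\ge10$, so there is no other pencil of degree $\le4$. Two distinct lifts $Z_1,Z_2$ in a member of this pencil share one point $x$, and $Z_1+Z_2\sim a(x)+\pi^*M$.
\end{itemize}
So $A$ determines the case, and then $\Gamma$, provided $S_1\to A$ is birational.

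Suppose $A+t=A$. Let $Z\in S_1$ be general, and let $Z'\in S_1$ satisfy $Z'\sim Z+t$. We show that $Z'=Z$, which proves both birationality and triviality of the stabilizer. The common tangent direction $\xi\in T_0P=H^1(C,\eta^{-1})$ is killed by the sections of $M$ defining $\bar Z$ and $\bar Z'$. If $\bar Z\ne\bar Z'$, then $\xi$ is killed by all of $H^0(M)$. It then lies in a fixed space of dimension $\le3$, although $A$ generates $P$. So $\bar Z=\bar Z'$, and $-t$ is the sum of $a(x)$ over the flipped points $x\in Z$. One flip would make $\Gamma$ a point, and three would make $A$ a point. Two flips would give $\Gamma+t=\Gamma$, hence $t=0$ and two conjugate points in $Z$. All are impossible.

Since $C$ has no $g^3_8$, we have $h^0(2M)=3$, and $|\omega_C-2M|$ is very ample of dimension $g-5$. By the proof of Lemma \ref{lem:flip}, the lifts of its general members form an irreducible family. Step II there, with $\alpha=0$, gives a lift $Z'$ which is fixed in $|\pi^*M+Z'|$, so $h^0(Z')=1$. Hence the image $W$ of the family has dimension $g-5$. It is unique by Proposition \ref{prop:exc}.

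Finally, $\alpha\in W^\vee$ if and only if $\pi^*M+\alpha$ is effective. One implication is Lemma \ref{lem:flip}, and the other is clear in type II. As every member of $|2M|$ is a sum of two fibres, the condition reads $\pi^*M+\alpha\sim Z_1+Z_2$ with $Z_i\in S(f)$.
\end{proof}

Now let $\varepsilon\colon C\to Y$ be a double covering of a curve of genus $\gamma$, where either $\gamma=1$, or $\gamma=2$ and $\varepsilon(b_1)=\varepsilon(b_2)$. Let $C_*=C_0$ if $\varepsilon(b_1)=\varepsilon(b_2)$, and $C_*=C$ otherwise. Let $M=\varepsilon^*m$ with $m\in\Pic^{\gamma+1}Y$ general. The anti-invariant part of $\varepsilon_*\cO_C$ has degree $2\gamma-1-g<-2\gamma-2$, so $|2M|=\varepsilon^*|2m|$ on $C$. Also $\omega_*$ is a pull-back from $Y$, and Riemann--Roch gives
\[
|\omega_*-2M|=\varepsilon^*|\delta|,\qquad\delta\text{ general of degree }n:=g_*-2\gamma-3 .
\]
An \emph{$\varepsilon$-locus} is the closure $W\subset\cE$ of the image of an irreducible family of pairs $(\varepsilon^*m,Z)$ with $m$ and $\bar Z$ general. Such loci exist, since in type I one flip corrects the parity. Let $\Lambda\subset P$ be the image of
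\[
\lambda\colon S(\varepsilon)\to P,\qquad u\mapsto u-\sigma u .
\]
Up to translation, multiplication by $2$ on $P^+$ is $L\mapsto L-\sigma L=Z-\sigma Z$. Therefore
\begin{equation}\label{eq:double}
[2]W\approx\Lambda_1+\dots+\Lambda_n,\qquad\text{with each $\Lambda_i$ a component of $\Lambda$.}
\end{equation}

Suppose $\varepsilon$ is dihedral. Then the normalization $S$ of $S(\varepsilon)$ is connected, and $X:=S/\sigma$ is a double covering of $Y$. This covering is \'etale if $\varepsilon(b_1)=\varepsilon(b_2)$, and branched at the $\varepsilon(b_i)$ otherwise. So $g(X)\le3$. By item \eqref{it:corr} of Section \ref{sec:prelim}, $T$ restricts to an isogeny from the Prym variety $Q$ of $S\to X$ onto $P$, with $T^tT=2$. Hence $S\to X$ has $2(g+1-g(X))\ge16$ branch points.

The map $\lambda$ is the Abel--Prym map of $S$ followed by $T$. So it is birational, and $\Lambda$ generates $P$. The trace formula gives $\deg\Lambda=4g$. The Gauss map of $\Lambda$ is $S\to X$ followed by a complete linear system of degree at least $2g(X)+6$. It embeds $X$, and any seven points of $X$ are linearly independent.

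\begin{lemma}\label{lem:dih}
Let $\varepsilon$ be dihedral and $W$ an $\varepsilon$-locus. Then $\dim W=n$. Moreover, $W^\vee$ contains no translate of $A+A$, where $A$ is an irreducible curve of degree $2g$ which generates $P$ and has trivial stabilizer.
\end{lemma}
\begin{proof}
The dimension follows from \eqref{eq:double}. Let $\alpha\in W^\vee$. By Lemma \ref{lem:flip}, for general $m$ we have $\pi^*\varepsilon^*m+\alpha\sim u_1+\dots+u_{2\gamma+2}$ with $u_i\in S$. Then $2\alpha=\sum\lambda(u_i)$, and the tuple $(u_i)$ moves in a family of dimension at least $\gamma$. So among the distinct images of the $u_i$ in $X$, at least $\gamma$ move.

Differentiate the relation and use the independence of points of $X$. Over each moving point, the $u_i$ must come in conjugate pairs, which cancel. Hence $[2]W^\vee\subset\Lambda+\Lambda$. If $W^\vee$ contained a translate of $A+A$, Lemma \ref{lem:sums} would give $[2]A\approx\Lambda$. But $[2]A$ has degree $8g$.
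\end{proof}

\subsection{Coverings of double coverings}

We recall that the bigonal construction is symmetric. If $j$ is the involution of $X$ over $Y$, then $D$ is the normalization of the curve of lifts to $S$ of the orbits of $j$. Indeed $x\in D$ corresponds to the two points of $S$ containing it. This also holds for split coverings, with $S=C_1\sqcup C_2$ and $X=Y\sqcup Y$.

\begin{lemma}\label{lem:twist}
Suppose $\pi$ and $\pi'$ arise in this way from the same $S\to X$ and from commuting involutions $j\neq j'$ with $X/\langle j,j'\rangle=\PP^1$. If $b_1$ and $b_2$ have the same image in $\PP^1$, then $\pi'$ is a tetragonal transform of $\pi$.
\end{lemma}
\begin{proof}
Let $f\colon C\to Y\to\PP^1$ be the composition. Take $u_1,u_2,u_3,u_4\in S$ over $c,jc,j'c,jj'c$ respectively. The rule
\[
\{u_1,u_3\}\longmapsto\{u_1,u_2\}+\{u_1,\sigma u_2\}+\{u_3,u_4\}+\{u_3,\sigma u_4\}
\]
is a generically injective, equivariant map $D'\to S(f)$.
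\end{proof}

\begin{prop}\label{prop:biell}
Suppose $C$ and $C'$ have dihedral bielliptic maps and $\Lambda\approx\Lambda'$. Then $\pi'$ is isomorphic to $\pi$ or is a tetragonal transform of $\pi$.
\end{prop}
\begin{proof}
The normalization and the Gauss map of $\Lambda$ give $S\to X$. The map $\lambda$, known up to translation, gives $T\colon Q\to P$. So these data are common to $\pi$ and $\pi'$.

The polarizations induced on $Q$ and $P$ have Euler characteristics $2^{g(X)}$ and $2^g$. Since $T^tT=2$, we get $\deg T=2^{g(X)}$. The pull-back of $JY[2]$ lies in $\ker T$ and has this order. As $JX\to JS$ is injective, $JY[2]$ and $JY'[2]$ have the same image in $JX$.

If $g(X)=1$, this image is the kernel of the isogeny $X\to Y$, so $j=j'$. If $g(X)=2$, its non-zero elements are the classes $c-jc$ with $c$ a Weierstrass point. So $j$ and $j'$ agree on the Weierstrass points. Hence $j'=j$ or $j'=j\iota$, with $\iota$ the hyperelliptic involution. In the last case $\iota$ exchanges the two fixed points of $j$, so Lemma \ref{lem:twist} applies.
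\end{proof}

Let now $\pi$ be split over a curve $Y$ of genus $\gamma\in\{1,2\}$. The coverings $\varepsilon_i\colon D\to C_i$ are ramified, so $\varepsilon_i^*$ embeds the Prym variety $P_i$ of $\pi_i\colon C_i\to Y$ in $P$. The restriction of $\Theta$ to $P_i$ is its Prym polarization. The subvarieties $P_1$ and $P_2$ are complementary, and
\begin{equation}\label{eq:glue}
P=(P_1\times P_2)/JY[2],\qquad JC_i=(JY\times P_i)/JY[2].
\end{equation}
The maps $y\mapsto\pm y+t$ act trivially on $JY[2]$. So \emph{a shift does not change the Prym variety}.

Let $\Gamma_i\subset P_i$ be the Abel--Prym curves, so that $\Lambda=\Gamma_1\cup\Gamma_2$. Put $p_i=\dim P_i$, numbered so that $p_1\ge5$. Then $\pi_1$ has at least $8$ branch points, and $C_1$ is not hyperelliptic.

\begin{prop}\label{prop:split}
Let $\pi$ be split over $Y$. Assume $\gamma=1$, or $\gamma=2$ and $\dim\cE'\le g-6$. Then $\pi'$ is the split covering defined by $\pi_1$ and $h\circ\pi_2$, for some automorphism $h$ of $Y$ acting as $\pm1$ on $JY$.
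\end{prop}
\begin{proof}
\emph{Step I: a large subvariety of $\Sing\Theta$} (cf.\ \cite{De2}). Write $\pi_{1*}\cO=\cO\oplus\eta_1^{-1}$ and identify $P_1$ with $\Nm^{-1}(\omega_Y+\eta_1)\subset\Pic C_1$. For $i=1,2$, let $B_i$ be the set of its points of the form $\pi_1^*H+Z$ with $\deg H=\gamma-1+i$ and $Z\ge0$. Multiplication by $2$ maps each component of $B_i$ onto a translate of $(p_1+1-\gamma-2i)\Gamma_1$.

The translates by $\pi_1^*JY$ of the theta divisor of $C_1$ span the complete linear system of the polarization on $P_1$, and its base locus is $B_1$ (\cite{Mu2}, \cite[Section 1]{NO1}). By Riemann's singularity theorem, all its members are singular along $B_2$.

The restrictions to $P_1$ of the translates of $\Theta$ by $P_2$ also span a complete linear system. Indeed their span is invariant under $P_1\cap P_2$, hence under the theta group. So, for a suitable choice of origin,
\[
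\{z:z+P_2\subset\Theta\}=B_1+P_2,\qquad B_2+P_2\subset\Sing\Theta .
\]
Let $W$ be a component of $B_2+P_2$. It has dimension $g-\gamma-3$.

\emph{Step II: $N(\Gamma')\approx\Gamma_1$, where $N:=\varepsilon_{1*}\colon P\to P_1$.} The map $N$ is $2$ on $P_1$ and $0$ on $P_2$. It maps $\Gamma$ onto $\Gamma_1$ with degree two.

If $\gamma=2$, then $W\subset V'$ for dimension reasons. So $W+\Gamma'+\Gamma'$ lies in $\Theta$. Being stable under $P_2$, it lies in $B_1+P_2$. Applying $N$ and comparing dimensions, we get
\[
N(\Gamma')+N(\Gamma')+(p_1-5)\Gamma_1\approx(p_1-3)\Gamma_1,
\]
and Lemma \ref{lem:sums} applies.

If $\gamma=1$, then $W$ has codimension $4$, so it lies in $\cE'$ by \eqref{eq:codim}. By Proposition \ref{prop:exc} and (c), it is an $\varepsilon'$-locus for a bielliptic map $\varepsilon'$. The connected stabilizer of $[2]W\approx(p_1-4)\Gamma_1+P_2$ is $P_2$. By \eqref{eq:double} and Lemma \ref{lem:sums}, $\pi'$ is split and $[2]W\approx n_1\Gamma_1'+n_2\Gamma_2'$ with $n_1+n_2=g-4$. The connected stabilizer of such a sum is $0$, $P_1'$ or $P_2'$. So after renumbering, $P_2'=P_2$, $P_1'=P_1$ and $n_1=p_1-4$. Applying $N$ and Lemma \ref{lem:sums}, we find $[2]\Gamma_1'\approx[2]\Gamma_1$. Hence $N(\Gamma')=\Gamma_1'\approx\Gamma_1$.

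\emph{Step III: conclusion.} Step II gives a morphism $\varepsilon_1'\colon D'\to C_1$. It has degree $2$, because $\Gamma$ and $\Gamma'$ have the same class. It carries $\sigma'$ to $\sigma_1$, because $\Gamma_1$ has trivial stabilizer. So $\pi'$ is split over $Y$, with factors $C_1$ and some $C_2'$.

On $JD'$ we have $N(1-\sigma')=(1-\sigma_1)\varepsilon'_{1*}$, so $\varepsilon_{1*}'=N$ on $P$. Therefore $P_2'=P_2$, and $\varepsilon_1'^*$ is the same embedding of $P_1$ as $\varepsilon_1^*$. By \eqref{eq:glue} there is a polarized isomorphism $JC_2\simeq JC_2'$ which is the identity on $JY$ and on $P_2$. By Torelli's theorem it is induced, up to sign, by an isomorphism $C_2\simeq C_2'$. The latter commutes with the involutions, and descends to the required $h$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:main}}\label{sec:end}

The three conditions are sufficient by Lemma \ref{lem:if}, by \eqref{eq:glue} and by Lemma \ref{lem:jac}. Conversely, let $\pi\not\simeq\pi'$ have the same Prym variety. If it is a Jacobian or a product of Jacobians, then (c), Lemma \ref{lem:jac} and Torelli's theorem give condition (3). Assume it is not. Then $\dim\Sing\Theta\le g-4$ by Proposition \ref{prop:exc}. We treat four cases in turn, each time excluding the previous ones.

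\emph{Case 1: one of the coverings, say $\pi$, has a base which is neither trigonal nor bielliptic, and is not split over a curve of genus $2$.}
By Propositions \ref{prop:key} and \ref{prop:exc}, $V'$ contains a component $W$ of $\cE$ of dimension $g-6$. It also contains $\sigma W$, so
\[
\Gamma'+\Gamma'\subset(W\cup\sigma W)^\vee .
\]
By Lemma \ref{lem:dih}, $W$ is not an $\varepsilon$-locus. Hence $d=4$, $s=2$, and the type is I.

The system $|\omega_0-2M|$ has degree $2g-8$ and dimension $g-6$, and the node is not a base point. Its fixed part has degree $\le1$, since otherwise $C$ would have a $g^4_{10}$. Suppose the moving part is not birational. As $C$ is not trigonal, it then has degree $2$ onto a curve of degree $g-4$ in $\PP^{g-6}$. This curve has arithmetic genus $\le2$ and geometric genus $\ge2$, so it is smooth of genus $2$. The double covering is dihedral by our assumption. In either case Lemma \ref{lem:flip} applies.

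Since $C$ has no $g^3_8$, every member of $|2M|$ on $C$ is a sum of two fibres of $f$. Hence $\Gamma'+\Gamma'\approx A_1+A_2$, where the $A_i$ are images of components of $S(f)$. Lemmas \ref{lem:sums} and \ref{lem:rec} give condition (1).

\emph{Case 2: one of the coverings is split over an elliptic curve.}
Proposition \ref{prop:split} gives condition (2).

\emph{Case 3: one of the bases is trigonal or bielliptic.}
We may assume $\dim\cE\ge\dim\cE'$. By Lemmas \ref{lem:trig} and \ref{lem:dih}, $\dim\cE\ge g-5$, so $C$ is trigonal or bielliptic. Let $W$ be a component of $\cE$ of maximal dimension. It is the locus of Lemma \ref{lem:trig} or an $\varepsilon$-locus.

Suppose $W\subset V'$. Then $\Gamma'+\Gamma'\subset W^\vee$, so $C$ is trigonal by Lemma \ref{lem:dih}. Lemmas \ref{lem:trig} and \ref{lem:sums} give $\Gamma'\approx A$, and Lemma \ref{lem:rec} gives condition (1).

Otherwise $W$ is also a component of maximal dimension of $\cE'$, and $C'$ is trigonal or bielliptic. If both curves were trigonal, we would get $A\approx A'$ and so $\Gamma\approx\Gamma'$. If just one were trigonal, the two descriptions of $W^\vee$ in Lemmas \ref{lem:trig} and \ref{lem:dih} would conflict. So both are bielliptic. Then $\Lambda\approx\Lambda'$ by \eqref{eq:double} and Lemma \ref{lem:sums}, and Proposition \ref{prop:biell} gives condition (1).

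\emph{Case 4: both coverings are split over curves of genus $2$.}
Here $\dim\cE'\le g-6$, so Proposition \ref{prop:split} applies, and $h$ is the hyperelliptic involution of $Y$. On $X=Y\sqcup Y$, let $j$ and $j'$ exchange the two copies by the identity and by $h$ respectively. Lemma \ref{lem:twist} gives condition (1). \qed

\section{Applications}\label{sec:appl}

\subsection{The size of the fibres}

\begin{proof}[Proof of Corollary \ref{cor:size}]
If $P$ is a Jacobian, the fibre is a point by Lemma \ref{lem:jac}. Suppose the fibre contains a covering as in Case 1. Its base has at most one pencil of degree $4$, since two would factor through a double covering of a curve of genus $\le1$. Each half of $S(f)$ yields at most one other point of the fibre. So the fibre has at most three points. In Cases 3 and 4, starting from a point of the fibre with $\dim\cE$ maximal, the proof leaves at most one other point.

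Let $\pi$ be split over an elliptic curve $Y$. The bielliptic map is unique, and by Proposition \ref{prop:split} the fibre consists of the shifts of $\pi$. The covering $\pi_i$ has $2p_i$ branch points, with $p_1+p_2=g$. A map $y\mapsto\pm y+t$ defining a shift sends some branch point of $\pi_2$ to one of $\pi_1$. So there are at most $8p_1p_2\le8\lfloor g^2/4\rfloor$ shifts.

Take $p_2=\lfloor g/2\rfloor$, with $Y$ and the branch points general. Then these $8p_1p_2$ maps are distinct, and each produces exactly one common branch point. An isomorphism between two shifts induces an automorphism of $Y$ matching the two unordered pairs of branch divisors. By generality, no non-trivial automorphism of $Y$ preserves either divisor, and none carries one to the other. So the shifts are pairwise non-isomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nine}}

Put $e=(1:1:0)$, $e_0=(1:0:0)$ and $e_1=(0:1:0)$. Consider the threefolds in $\PP^2\times\PP^2$ with equation
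\[
(x_0y_0+x_1y_1)^2+G(x,y)=0,
\]
where $G$ has bidegree $(2,2)$. Let $\mathcal G$ be the space of forms $G$ vanishing on $\{e\}\times\PP^2$ and on $\PP^2\times\{e_0\}$. Let $\mathcal G_1\subset\mathcal G$ consist of those also vanishing on $\PP^2\times\{e_1\}$. The fibres over $x=e$ and $y=e_0$ are double lines, and for $\mathcal G_1$ so is the fibre over $y=e_1$.

These disjoint lines form the base locus of each family. At a point of one of them, the derivatives of $G$ along the base of the projection take arbitrary values. By a dimension count and Bertini's theorem, the general member of either family is smooth.

Over any other point of either plane, the fibre is a general conic with at most two prescribed values of its equation. Among such conics, those of rank $\le1$ have codimension $3$. So a general member of either family has no further fibre of rank $\le1$.

For a smooth conic bundle over $\PP^2$, the discriminant is nodal, with nodes exactly at the double lines. It carries an admissible covering, ramified at the nodes, whose Prym variety is the intermediate Jacobian \cite[Proposition 1.2 and Th\'eor\`eme 2.1]{Be2}. For general $G\in\mathcal G$ both discriminants are sextics with one node. Normalizing, we obtain $\pi,\pi'\in\cR_{9,2}$ with the same Prym variety.

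For general $G\in\mathcal G_1$ the two discriminants have one and two nodes. So the two classifying maps to $\overline{\mathcal M}_{10}$ differ at some smooth member of $\mathcal G$, hence at the general one. Thus $\pi\not\simeq\pi'$.

Each condition of Theorem \ref{thm:main} would give a morphism of degree $\le4$ from $C_0$ or $C_0'$ to $\PP^1$. A plane sextic has none, because up to four distinct points impose independent conditions on cubics, which cut out its dualizing system. \qed

\begin{thebibliography}{ACGH}

\bibitem[Ac]{Ac} R. Accola, \emph{On Castelnuovo's inequality for algebraic curves I}, Trans. Amer. Math. Soc. 251 (1979).
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.
\bibitem[Be1]{Be1} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).
\bibitem[Be2]{Be2} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).
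\bibitem[De1]{De1} O. Debarre, \emph{Sur les vari\'et\'es de Prym des courbes t\'etragonales}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[De2]{De2} O. Debarre, \emph{Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3}, Duke Math. J. 57 (1988).
\bibitem[Do]{Do} R. Donagi, \emph{The fibers of the Prym map}, Contemp. Math. 136 (1992).
\bibitem[FHL]{FHL} W. Fulton, J. Harris, R. Lazarsfeld, \emph{Excess linear series on an algebraic curve}, Proc. Amer. Math. Soc. 92 (1984).
\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).
\bibitem[Ik]{Ik} A. Ikeda, \emph{Global Prym--Torelli theorem for double coverings of elliptic curves}, Algebr. Geom. 7 (2020).
\bibitem[IL]{IL} E. Izadi, H. Lange, \emph{Counter-examples of high Clifford index to Prym--Torelli}, J. Algebraic Geom. 21 (2012).
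\bibitem[JP]{JP} T. J\'ozefiak, P. Pragacz, \emph{Ideals generated by Pfaffians}, J. Algebra 61 (1979).
\bibitem[Ke]{Ke} C. Keem, \emph{On the variety of special linear systems on an algebraic curve}, Math. Ann. 288 (1990).
\bibitem[LN]{LN} M. Lahoz, J. C. Naranjo, \emph{Theta-duality on Prym varieties and a Torelli theorem}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[LO]{LO} H. Lange, A. Ortega, \emph{The trigonal construction in the ramified case}, arXiv:1902.00251.
\bibitem[MN]{MN} V. O. Marcucci, J. C. Naranjo, \emph{Prym varieties of double coverings of elliptic curves}, Int. Math. Res. Not. (2014).
\bibitem[MP]{MP} V. O. Marcucci, G. P. Pirola, \emph{Generic Torelli theorem for Prym varieties of ramified coverings}, Compos. Math. 148 (2012).
\bibitem[Mu1]{Mu1} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).
\bibitem[Mu2]{Mu2} D. Mumford, \emph{Prym varieties I}, in Contributions to analysis, Academic Press, 1974.
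\bibitem[NR]{NR} D. S. Nagaraj, S. Ramanan, \emph{Polarisations of type $(1,2,\dots,2)$ on abelian varieties}, Duke Math. J. 80 (1995).
\bibitem[Na1]{Na1} J. C. Naranjo, \emph{Prym varieties of bi-elliptic curves}, J. Reine Angew. Math. 424 (1992).
\bibitem[Na2]{Na2} J. C. Naranjo, \emph{The positive-dimensional fibres of the Prym map}, Pacific J. Math. 172 (1996).
\bibitem[NO1]{NO1} J. C. Naranjo, A. Ortega, \emph{Generic injectivity of the Prym map for double ramified coverings}, with an appendix by A. Verra, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[NO2]{NO2} J. C. Naranjo, A. Ortega, \emph{Global Prym--Torelli for double coverings ramified in at least six points}, J. Algebraic Geom. 31 (2022).
\bibitem[NS]{NS} J. C. Naranjo, I. Spelta, \emph{Generic Torelli for coverings of plane quintics ramified in two points}, arXiv:2209.15341.
\bibitem[Pa]{Pa} S. Pantazis, \emph{Prym varieties and the geodesic flow on $SO(n)$}, Math. Ann. 273 (1986).
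\bibitem[Re]{Re} S. Recillas, \emph{Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves}, Bol. Soc. Mat. Mexicana 19 (1974).
\bibitem[Sh]{Sh} V. V. Shokurov, \emph{Prym varieties: theory and applications}, Math. USSR Izv. 23 (1984).
\bibitem[SV]{SV} R. Smith, R. Varley, \emph{The Pfaffian structure defining a Prym theta divisor}, Contemp. Math. 397 (2006).
\bibitem[Ve]{Ve} A. Verra, \emph{The Prym map has degree two on plane sextics}, in The Fano Conference, Univ. Torino, 2004.
\bibitem[We]{We} G. Welters, \emph{Recovering the curve data from a general Prym variety}, Amer. J. Math. 109 (1987).

\end{thebibliography}

\end{document}
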